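# Maximum Bipartite Matching in $O(n^2\log n)$ Time by Counting Visits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chuzhoy and Khanna proved that a maximum matching in a bipartite graph with $n$ vertices and $m$ edges can be found by a deterministic combinatorial algorithm in $\tilde O(m^{1/3}n^{5/3})$ time. We give a short elementary proof, with the stronger bound $O(n^2\log n)$. The algorithm is an auction of about a dozen lines that uses only arrays, lists and integer counters. Its analysis consists of two counting arguments and relies on no outside result.

## 1. Introduction

Throughout, $G=(L,R,E)$ is a simple bipartite graph with $n$ vertices and $m\ge 1$ edges. Running times are for the standard RAM with $O(\log n)$-bit words.

**Theorem 1.** *The deterministic algorithm of Section 2 computes a maximum matching of $G$ in $O(n^2\log n)$ time.*

This implies the main theorem of Chuzhoy and Khanna [CK24a, Theorem 1.1] at every edge density.

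**Corollary 2.** *A maximum bipartite matching can be computed by a deterministic combinatorial algorithm in $\tilde O(m^{1/3}n^{5/3})$ time.*

*Proof.* Delete the isolated vertices. This takes $O(n+m)$ time, which is $O(m^{1/3}n^{5/3})$ because $1\le m\le n^2$. The remaining graph has $n'\le\min(n,2m)$ vertices, so $(n')^2\le(2m)^{1/3}n^{5/3}$. Apply Theorem 1 to it. ∎

### Previous results

The classical bound is $O(m\sqrt n)$, due to Hopcroft and Karp [HK73]. The following combinatorial algorithms improve it by a polynomial factor on dense graphs.

| Source | Time | Deterministic | Main tools |
|---|---|---|---|
| Chuzhoy, Khanna [CK24a] | $\tilde O(m^{1/3}n^{5/3})$ | yes | multiplicative weights, decremental shortest paths, cut-matching game |
| Chuzhoy, Khanna [CK24b] | $n^{2+o(1)}$ | no | an extension of the same framework |
| Bernstein, Blikstad, Saranurak, Tu [BBST24] | $n^{2+o(1)}$ | no | weighted push-relabel, directed expander hierarchy |
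| Bernstein, Blikstad, Li, Saranurak, Tu [BBLST25] | $O(n^2\log^{19}n)$ | no | weighted push-relabel, weak expander hierarchy, shortcuts, cut-matching game |
| [BBLST25] | $O(n^2\log^{46}n)$ | yes | the same, with a deterministic cut-matching game |
| Li, Li, Zhang [LLZ26] | $n^{2+o(1)}$ | no | adaptive edge weights, martingales, expander-based dynamic cut sampling |
| **This paper** | $O(n^2\log n)$ | **yes** | **counters** |

The papers [BBST24, BBLST25] also solve capacitated flow problems, and [LLZ26] also handles non-bipartite graphs. We do not address those problems.

Interior-point methods give randomized $\tilde O(m+n^{1.5})$ time [vdB+20]. They also give $m^{1+o(1)}$ time [CKL+22], even deterministically [vdB+23]. Li and Wice [LW26], building on [Li26], obtain $m^{1+o(1)}$ time without the interior-point loop, but they still need a dynamic min-ratio cut data structure. These algorithms are faster than ours on sparse graphs.

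### What is new

To our knowledge, the simplest previous proof of Corollary 2 is either the original one or the one through [BBLST25]. Both construct directed expanders with a cut-matching game and use them to compute approximate flows. Both then repeat this in residual graphs to reach an exact solution.

Our proof uses none of these steps. One run of an auction gives the exact answer, and Sections 2–4 contain the whole proof. It also lowers the deterministic bound of [BBLST25] for bipartite matching from $O(n^2\log^{46}n)$ to $O(n^2\log n)$.

### The idea and its sources

In a basic auction, each right vertex $v$ has a price that rises by one whenever $v$ changes hands. Prices may rise to order $n$, and after every rise all neighbors of $v$ may look at $v$ again. This costs $O(mn)$ time.

We let a price jump by about $k$ once $k$ different neighbors have looked at it from levels at most about $k$ below it. This limits the number of looks at each vertex to $O(n)$ for each power of two $k$.

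Large price jumps usually make an auction inexact. Here, however, the $k$ neighbors that caused a jump are trapped just below the new price until it moves again. Their levels cannot decrease, and they cannot exceed that price. So each vertex's last jump crosses only a range that is crowded with left vertices. Since there are at most $n$ left vertices, some level is in no crowded range, and this level yields a vertex cover as small as the matching.

Prices, levels and the search for an unused level come from auction and push-relabel algorithms [Ber88, GT88]. Keeping the best proposer is as in [GS62].

Two further devices come from the incremental topological ordering algorithm for dense graphs of Bender, Fineman, Gilbert and Tarjan [BFGT16]. They keep one counter per vertex and distance scale, and they re-examine an edge only when one end reaches the last-seen label of the other. In their setting, acyclicity bounds the labels.

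Examining long edges rarely is also the principle of weighted push-relabel [BBST24], where the lengths come from an expander hierarchy. The new ingredient here is the trapping argument, which needs neither acyclicity nor expansion.

## 2. The algorithm

Let $H$ be the power of two with $2|L|<H\le 4|L|$.

A *block* is a set of integers of the form
$$\{a2^j,\ a2^j+1,\ \dots,\ (a+1)2^j-1\},\qquad a,j\in\{0,1,2,\dots\}.$$
Any two blocks are nested or disjoint. The two halves of a block of size greater than one are blocks. Hence, if $x<y$, the smallest block containing $x$ and $y$ has $x$ in its lower half and $y$ in its upper half.

The algorithm maintains the following data.

- Each $u\in L$ has a *level* $\ell(u)$, initially $0$.
- Each $v\in R$ has a *price* $p(v)$, initially $0$, and a partner $\mathrm{mate}(v)$, initially nil.
- Each $v\in R$ has a *counter* $c(v,B)$ for each block $B$, initially $0$.
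- Each $u\in L$ has lists $Q(u,0),Q(u,1),\dots$. The list $Q(u,t)$ holds the neighbors that $u$ is due to visit at level $t$. Initially $Q(u,0)$ holds all neighbors of $u$, and the other lists are empty.

Section 3 shows that only $O(H)$ counters or lists per vertex are needed.

```
 1  for each u0 in L:
 2      u ← u0
 3      while u ≠ nil and ℓ(u) < H:
 4          if Q(u, ℓ(u)) is empty:
 5              ℓ(u) ← ℓ(u) + 1
 6          else:
 7              remove the first vertex v from Q(u, ℓ(u))
 8              B ← the smallest block containing ℓ(u) and p(v)
 9              c(v,B) ← c(v,B) + 1
10              if c(v,B) = |B|:  p(v) ← 1 + max B
11              add v to Q(u, p(v))
12              if mate(v) = nil or ℓ(mate(v)) < ℓ(u):  swap u and mate(v)
13  return M = { (mate(v), v) : mate(v) ≠ nil }
```

The swap in line 12 makes $u$ the new mate of $v$. The loop then continues with the displaced mate, if there was one.

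When lines 7–12 are executed, we say that $u$ *visits* $v$ at level $\ell(u)$, and that the visit is *charged* to $B$. If the test in line 10 succeeds, we say that $v$ *fills* $B$.

**Lemma 3 (invariants).** *Levels and prices never decrease. Between iterations of the while loop, the following hold.*

*(a) The lists of each $u\in L$ partition its neighbors, and $v\in Q(u,t)$ implies $\ell(u)\le t\le p(v)$. In particular, $\ell(u)\le p(v)$ for every edge $uv$.*

*(b) If $v$ has been visited at level $i$, then $v$ has a mate, and $\ell(\mathrm{mate}(v))\ge i$.*

*(c) The pairs $(\mathrm{mate}(v),v)$ form a matching. At termination, every unmatched vertex of $L$ has level $H$.*

*Proof.* Line 5 raises a level. Line 10 raises a price, because $p(v)\in B$ beforehand.

(a) This holds initially. A vertex leaves a level only when its list for that level is empty. The vertex $v$ removed in line 7 is put back in line 11 at index $p(v)\ge\ell(u)$.

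(b) This holds just after line 12 of the visit. Afterwards, a mate is replaced only by a vertex of higher level.

(c) The current vertex $u$ is always unmatched: it is either a new $u_0$ or has been displaced from its only partner. So line 12 preserves the matching property. A vertex stops being current only when it becomes matched or reaches level $H$, and it becomes current again whenever it is displaced. ∎

The next lemma is used for both the running time and correctness.

**Lemma 4.** *Fix $v\in R$ and a block $B$. At most $|B|$ visits to $v$ are charged to $B$, and they are made by distinct vertices.*

*Proof.* A visit to $v$ is charged to $B$ only while $p(v)\in B$. The $|B|$-th such visit moves $p(v)$ above $B$ for good. This proves the first claim, and also the second when $|B|=1$.

Suppose $|B|>1$ and a visit of $u$ to $v$ is charged to $B$. At line 8 we have $\ell(u)\le p(v)$ by Lemma 3(a), and the two are unequal since $|B|>1$. So $\ell(u)$ is in the lower half of $B$ and $p(v)$ is in the upper half.

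By line 11, every later visit of $u$ to $v$ is at a level at least this price. That level is not in the lower half of $B$, so the later visit is not charged to $B$. ∎

## 3. Running time

By Lemma 4, a filled block has size at most $|L|<H$. It contains the level of a visit, which is less than $H$. So it lies inside the block $\{0,\dots,H-1\}$. Thus prices never exceed $H$, and every charged block lies inside $\{0,\dots,2H-1\}$.

The blocks inside $\{0,\dots,2H-1\}$ come in $\log_2H+2$ sizes. The blocks of any one size have total size $2H$. By Lemma 4, each $v\in R$ therefore receives at most
$$\sum_B|B|=2H(\log_2H+2)$$
visits. Line 5 is executed at most $H$ times for each $u\in L$. Hence the total number of iterations of the while loop is at most
$$|L|\,H+2\,|R|\,H(\log_2H+2)=O(n^2\log n).$$

Each left vertex needs $H+1$ linked lists, and each right vertex needs $4H-1$ counters. We keep these in arrays, initialized in $O(n^2)$ time.

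Line 8 takes constant time. The smallest block containing $x,y\le H$ has size $2^j$, where $j$ is the bit length of the exclusive-or of $x$ and $y$, with $j=0$ if $x=y$. The bit lengths of all numbers below $2H$ can be tabulated in $O(H)$ time. If the blocks are numbered as in a binary heap, this block has index $\lfloor(2H+x)/2^j\rfloor$.

Every iteration therefore takes constant time. The algorithm runs in $O(n^2\log n)$ time and $O(n^2)$ space.

## 4. The matching is maximum

In this section, $\ell$, $p$ and $\mathrm{mate}$ denote their final values. We construct a vertex cover with at most $|M|$ vertices.

**Step 1: trapped vertices.** For each $v\in R$ with $p(v)>0$, let $B_v$ be the last block that $v$ filled. Prices change only in line 10, so
$$p(v)=1+\max B_v .$$
Let $W_v$ be the set of vertices that made a visit to $v$ charged to $B_v$. By Lemma 4, $|W_v|=|B_v|$.

Each $w\in W_v$ visited $v$ at a level in $B_v$, and levels never decrease. Also, $\ell(w)\le p(v)$ by Lemma 3(a). Therefore
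$$\min B_v\le\ell(w)\le 1+\max B_v\qquad\text{for all } w\in W_v. \tag{1}$$
Since $v$ was visited at a level in $B_v$, Lemma 3(b) shows that $v$ is matched and
$$\ell(\mathrm{mate}(v))\ge\min B_v. \tag{2}$$

**Step 2: a gap.** Let $B_{v_1},\dots,B_{v_k}$ be the distinct inclusion-maximal blocks among the $B_v$. They are pairwise disjoint, and their union contains every $B_v$.

By (1), a vertex $w\in L$ can belong to $W_{v_i}$ only if $B_{v_i}$ contains $\ell(w)$ or $\ell(w)-1$. By disjointness, this happens for at most two indices $i$. Hence
$$\Big|\bigcup_v B_v\Big|=\sum_{i=1}^k|B_{v_i}|=\sum_{i=1}^k|W_{v_i}|\le 2|L|<H.$$
So some $\theta\in\{0,\dots,H-1\}$ belongs to no $B_v$.

**Step 3: the cover.** Let
$$C=\{u\in L:\ell(u)\le\theta\}\ \cup\ \{v\in R:p(v)>\theta\}.$$
Every edge $uv$ satisfies $\ell(u)\le p(v)$, so $C$ is a vertex cover. We check both kinds of vertex in $C$.

- If $u\in C\cap L$, then $\ell(u)<H$, so $u$ is matched by Lemma 3(c).
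- If $v\in C\cap R$, then $p(v)>\theta\ge0$, so $B_v$ is defined and $\max B_v\ge\theta$. Since $B_v$ is an interval that avoids $\theta$, we get $\min B_v>\theta$. By (2), $v$ is matched to a vertex of level greater than $\theta$, which is not in $C$.

Thus every vertex of $C$ is matched, and no edge of $M$ has both ends in $C$. It follows that $|C|\le|M|$.

Every matching has at most $|C|$ edges, because its edges are disjoint and each meets $C$. So $M$ is a maximum matching. Together with Section 3, this proves Theorem 1. ∎

## 5. Further consequences

The proofs of Theorem 1 and Corollary 2 are complete. We record three by-products.

**Corollary 2 holds without logarithmic factors.** Let $v\in R$ have degree $d$. By Lemma 4, $c(v,B)\le\min(|B|,d)$. So the number of visits to $v$ is at most
$$\sum_{j\ge0}\frac{2H}{2^j}\min(2^j,d)\le 2H\big(\log_2(1+d)+3\big).$$
Summing over $v$ and using concavity of the logarithm, the running time is $O(n^2\log(2+m/n))$. After isolated vertices are deleted we have $m/n\ge1/2$, so $\log(2+m/n)=O((m/n)^{1/3})$. The running time is therefore $O(m^{1/3}n^{5/3})$.

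**Vertex arrivals.** The algorithm does not need the edges of $u_0$ until line 1 reaches $u_0$. Section 4 uses only the lower bound $H>2|L|$, so it applies after every round of the outer loop to the graph seen so far. Suppose left vertices arrive one at a time with their edges, and a bound $n$ on the total number of vertices is known. Taking $H$ to be the power of two with $2n<H\le4n$, we maintain an exact maximum matching after every arrival in $O(n^2\log n)$ total time.

**Uniform vertex capacities.** Corollary 1.2 of [CK24a] concerns directed maximum $s$–$t$ flow with identical vertex capacities. Its running time also improves to $O(n^2\log n)$. We recall the standard reduction.

Assume there is no arc from $s$ to $t$, since otherwise the flow is unbounded. Let $S$ be the out-neighbors of $s$ and $T$ the in-neighbors of $t$, and delete $s$ and $t$. By scaling and flow integrality, it suffices to find a largest family of vertex-disjoint $S$–$T$ paths. Each vertex of $S\cap T$ can be taken as a path by itself and deleted. Let $I$ be the set of vertices outside $S\cup T$.

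Form a bipartite graph with left vertices $x^+$ for $x\in S\cup I$ and right vertices $y^-$ for $y\in T\cup I$. Join $x^+$ to $y^-$ if $xy$ is an arc or $x=y\in I$.

Any $k$ disjoint $S$–$T$ paths can be shortened so that their interior vertices lie in $I$. Their arcs, together with $x^+x^-$ for each unused $x\in I$, then give a matching of size $|I|+k$.

Conversely, a matching of size $|I|+k$, read as a set of arcs and loops, forms vertex-disjoint paths and cycles. An $S$–$T$ path among them has one more arc than it has vertices in $I$. Every other path or cycle has at most as many arcs as vertices in $I$. So at least $k$ of the paths run from $S$ to $T$.
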